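\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\Hh}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cc}{\mathfrak c}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sn}{\mathsf n}
\newcommand{\bs}{\mathbf s}
\newcommand{\e}{\varepsilon}
\newcommand{\hf}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The secondary term in the second moment]
{The Period-Four Secondary Term in the Second Moment of $L(\hf,\chi_D)$,
and Its Analogue over $\Q$}
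\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be an odd prime power. The second moment of quadratic Dirichlet
$L$-functions over the hyperelliptic ensemble $\Hh_{2g+1}$ has been known
up to an error of square-root size, $O(q^{g+\e g})$. We lower the error to
$O(q^{2g/3+\e g})$ and find a secondary term of order $g^3q^{3g/4}$, whose
coefficients depend on the genus with minimal period exactly four.
The argument also works over $\Q$. Under the Riemann hypothesis for
$\zeta(s)$ alone, the smoothed second moment of $L(\hf,\chi_{8d})$ has a
secondary term of order $X^{3/8}(\log X)^3$ and error $O(X^{6/17+\e})$.
Under the generalized Riemann hypothesis the error is $O(X^{1/3+\e})$.
Unconditionally, the remainder after the principal term is not
$o(X^{3/8}(\log X)^3)$, and the recent zero-free half-plane for $\zeta(s)$
shows that it is $O(X^{7/16+\e})$.
\end{abstract}
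\maketitle

\section{Introduction}

Fix an odd prime power $q$, let $\Hh_{2g+1}$ be the set of monic
square-free polynomials of degree $2g+1$ in $\F_q[T]$, and put
$$
M_k(g):=\sum_{D\in\Hh_{2g+1}}L(\hf,\chi_D)^k .
$$
The recipe of \cite{CFKRS}, carried over to function fields in \cite{AK},
predicts the principal term of $M_k(g)$. It says nothing about what lies
below the square root of the size of the family.

For $k=1$, Florea \cite{Fl1} discovered a term of size $gq^{2g/3}$ in that
range, and Jung \cite{Jung} showed that it comes from three poles and
depends on $g\bmod3$. For $k=2$, the known results stop at the square root.
Florea \cite{Fl2} obtained the predicted formula with error
$O(q^{g+\e g})$ for primes $q\equiv1\bmod4$. Over $\Q$, after work of Jutila
\cite{Jut} and Soundararajan \cite{Sound}, Sono \cite{Sono} obtained the
error $O(X^{1/2+\e})$ for the smoothed second moment.

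We go below the square root for the second moment in both settings. If $X$
is the size of the family, there is a secondary term of order
$X^{3/8}(\log X)^3$. Over $\F_q(T)$ it comes from four poles of order four
on one circle.

\begin{theorem}\label{thm:ff}
Let $q$ be an odd prime power. There are real polynomials
$P,Q_0,Q_1,Q_2,Q_3$ of degree at most three, depending only on $q$, such
that for every $\e>0$
\begin{equation}\label{eq:ff}
M_2(g)=q^{2g+1}P(g)+q^{3g/4}\,Q_{g\bmod4}(g)
+O_{q,\e}\bigl(q^{2g/3+\e g}\bigr).
\end{equation}
The coefficient of $g^3$ in $Q_m$ is
\begin{equation}\label{eq:alpha}
\alpha_m=\sum_{k=0}^3i^{km}\,\nu\bigl(i^kq^{-1/4}\bigr),
\end{equation}
where $\nu$ is given by the Euler product \eqref{eq:nu}. All four values of
$\nu$ are nonzero, so $m\mapsto\alpha_m$ has minimal period exactly $4$.
\end{theorem}

To state the result over $\Q$, let $W$ be smooth and compactly supported in
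$(0,\infty)$, write $\widehat W(w)=\int_0^\infty W(x)x^{w-1}dx$, and put
$$
M_2(X;W):=\sum_{\substack{d\ge1\\ d\text{ odd, square-free}}}
L(\hf,\chi_{8d})^2\,W(d/X).
$$
Let $\Theta$ be the supremum of the real parts of the zeros of the Riemann
zeta function.

\begin{theorem}\label{thm:Q}
There are polynomials $P_W,Q_W$ of degree at most three such that for
$X\ge2$ and every $\e>0$
\begin{equation}\label{eq:Q}
M_2(X;W)=XP_W(\log X)+X^{3/8}Q_W(\log X)
+O_{W,\e}\bigl(X^{\Theta/2+\e}+X^{6/17+\e}\bigr).
\end{equation}
The cubic coefficient of $Q_W$ is $\nu_\Q\widehat W(3/8)$, where $\nu_\Q$ is
the nonzero constant \eqref{eq:nuQ}. If the Lindel\"of hypothesis holds for
quadratic characters at $s=\hf$, then $6/17$ may be replaced by $1/3$.
Without any hypothesis, if $\widehat W(3/8)\ne0$, then
\begin{equation}\label{eq:omega}
M_2(X;W)-XP_W(\log X)\ne o\bigl(X^{3/8}(\log X)^3\bigr).
\end{equation}
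\end{theorem}

Since $6/17<3/8$, the secondary term in \eqref{eq:Q} dominates the error as
soon as $\Theta<3/4$. The preprint \cite{OAI} gives $\Theta\le7/8$, and with
it
$$
M_2(X;W)=XP_W(\log X)+O_{W,\e}(X^{7/16+\e}).
$$
No other statement in this paper uses \cite{OAI}.

The new term is created by the square-free condition. We start from the
multiple Dirichlet series of type $A_3$, which includes all discriminants
and has no secondary pole. Sieving it produces a sum of twisted series over
a modulus $m$. Instead of bounding each twisted series separately, we apply
its functional equation and then sum over $m$. For each dual discriminant
$d$, that sum is essentially $L(4w-\hf,\chi_d)^4$. The everywhere unramified
characters give poles on $\Re w=3/8$. The others are controlled by the
quadratic large sieve or by Weil's theorem.

Section~\ref{sec:prelim} sets up the functional equation and the sieve for
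both fields at once. Section~\ref{sec:dual} continues the moment series and
reduces the two theorems to the evaluation of its secondary poles.
Section~\ref{sec:secondary} carries out that evaluation and compares the
argument with earlier work.

\section{Preliminaries and the decomposition of the moment series}
\label{sec:prelim}

In this section we express the Dirichlet series of the second moment as a
sum of series with a functional equation; the outcome is \eqref{eq:decomp}.
We work with square classes and Hilbert symbols, so no Gauss sums occur and
no congruence condition on $q$ is needed.

\subsection{Notation and quoted estimates}

Throughout, $K$ is $\Q$ or $\F_q(T)$, and $S$ is a finite set of places
containing $\infty$, and also $2$ if $K=\Q$. Put
$$
\K=K^\times/K^{\times2},\qquad \K_v=K_v^\times/K_v^{\times2},\qquad
\K_S=\prod_{v\in S}\K_v .
$$
The letter $f$ denotes a complex function on $\K_S$. Implied constants may
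depend on $K$, $S$, $f$ and $\e$. For a nonarchimedean place $v$, we write
$p=|v|$ for the size of the residue field.

A class $d\in\K_v$ defines the character $(d,\cdot)_v$ through the Hilbert
symbol. For nonarchimedean $v$, let $\cc_v(d)$ be the norm of its conductor.
Let $\chi_d(v)$ be its value at a uniformizer if it is unramified, and $0$
otherwise, and put $L_v(s,d)=(1-\chi_d(v)p^{-s})^{-1}$. At the real place put
$\cc_v=1$ and $L_v(s,d)=\pi^{-(s+a)/2}\Gamma(\frac{s+a}2)$, with $a=0$ for
$d>0$ and $a=1$ for $d<0$.

A subscript $S$ indicates a product over $v\in S$, and a superscript $S$ a
product over $v\notin S$. We write $\cc=\cc_S\cc^S$ and
$\zeta^S(s)=L^S(s,1)$. Set
$$
G_v(s,d):=\cc_v(d)^{1/2-s}\,\frac{L_v(1-s,d)}{L_v(s,d)} .
$$
This function is holomorphic for $\Re s<1$, and polynomially bounded in
closed vertical strips there. With $\Delta=1$ for $\Q$ and $\Delta=q^{-2}$
for $\F_q(T)$, the functional equation for $d\in\K$ is
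\begin{equation}\label{eq:FE}
L^S(s,d)=\bigl(\Delta\,\cc^S(d)\bigr)^{1/2-s}\,G_S(s,d)\,L^S(1-s,d).
\end{equation}

There are $O(N)$ classes $d\in\K$ with $\cc(d)\le N$. Call $d$ \emph{polar}
if $\cc(d)=1$. The polar classes are $d=1$ for $\Q$, and the two constant
classes for $\F_q(T)$. For all other $d$ the function $L^S(s,d)$ is entire.
For polar $d$ it becomes entire on multiplication by
$$
\ell(s):=s-1\quad(K=\Q),\qquad \ell(s):=1-q^{2-2s}\quad(K=\F_q(T)).
$$

Fix $\vartheta\ge0$ such that
\begin{equation}\label{eq:theta}
L^S(\hf,d)\ll\cc(d)^{\vartheta+\e}.
\end{equation}
Over $\Q$ one may take $\vartheta=1/6$, by \cite{CI} and \cite{PY}.
We also use the fourth moment bound
\begin{equation}\label{eq:fourth}
\sum_{1<\cc(d)\le N}|L^S(s,d)|^4\ll N^{1+\e}|s|^2
\qquad(\Re s\in[\hf,1]\text{ fixed}).
\end{equation}
Over $\Q$ this follows from \cite[Theorem~2]{HB}. Theorem~1 of the same
paper is the quadratic large sieve
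\begin{equation}\label{eq:LS}
\sideset{}{^*}\sum_{n\le N}\Bigl|\ \sideset{}{^*}\sum_{m\le M}
t_m\Bigl(\frac mn\Bigr)\Bigr|^2\ll(MN)^\e(M+N)\sum_m|t_m|^2,
\end{equation}
where the stars restrict the sums to odd square-free positive integers.

Over $\F_q(T)$, Weil's theorem gives
\begin{equation}\label{eq:Weil}
\sum_{\deg v=k}\chi_d(v)\ll q^{k/2}\log\cc(d)\qquad(\cc(d)>1).
\end{equation}
It also gives the Lindel\"of bound for $\Re s\ge\hf$ (see \cite{AT}). Hence
\eqref{eq:fourth} holds there too, and we may take $\vartheta=0$.

\subsection{Poisson summation over square classes}

For a function $\psi$ on $\K_v$, define
$$
\sH_v\psi(n):=|\K_v|^{-1/2}\sum_{d\in\K_v}\psi(d)(d,n)_v .
$$
Then $\sH_v^2=1$. Let $\sG_v(s)$ be multiplication by $G_v(s,\cdot)$, and put
\begin{equation}\label{eq:M}
\sG_v^*(s):=\sH_v\sG_v(s)\sH_v,\qquad
\sM_v(s):=\sG_v^*(s)\,\sG_v(s)^2\,\sG_v^*(s).
\end{equation}
Their tensor products over $S$ act on functions on $\K_S$.

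Suppose that $p$ is odd. We write $(a,b,c)$ for the function on $\K_v$ that
equals $a+b\chi_d(v)$ on the two unit classes and $c$ on the two classes of
odd valuation. For a unit $u$ and a class $d$ of odd valuation we have
$(u,d)_v=\chi_u(v)$, and two units pair trivially. Therefore
\begin{equation}\label{eq:H}
\sH_v(a,b,c)=(a,c,b).
\end{equation}
In this notation $G_v(s,\cdot)=(A,B,C)$, where
\begin{equation}\label{eq:ABC}
A=\frac{1-p^{-1}}{1-p^{2s-2}},\qquad
B=\frac{p^{s-1}-p^{-s}}{1-p^{2s-2}},\qquad C=p^{1/2-s}.
\end{equation}
Thus $\sG_v(a,b,c)=(Aa+Bb,\,Ba+Ab,\,Cc)$. Multiplying out \eqref{eq:M}, with
$A_2=A^2+B^2$, we find that $\sM_v(s)$ acts on triples by the matrix
\begin{equation}\label{eq:matrix}
\begin{pmatrix}
A^2A_2+B^2C^2&2A^2BC&AB(A_2+C^2)\\
2A^2BC&A_2C^2&2AB^2C\\
AB(A_2+C^2)&2AB^2C&B^2A_2+A^2C^2
\end{pmatrix}.
\end{equation}

\begin{lemma}[Poisson summation]\label{lem:poisson}
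Let $\psi_v=(a_v,b_v,c_v)$ for $v\notin S$, and suppose that
$\sum_v(|a_v-1|+|b_v|+|c_v|)<\infty$. Then
$$
\sum_{d\in\K}f(d)\prod_{v\notin S}\psi_v(d)
=\sum_{n\in\K}\sH_Sf(n)\prod_{v\notin S}\sH_v\psi_v(n).
$$
\end{lemma}

\begin{proof}
Let $S'\supseteq S$ be finite. The classes in $\K$ unramified outside $S'$
form a group of order $2^{|S'|}$. It embeds in $\K_{S'}$, which has order
$4^{|S'|}$. By Hilbert reciprocity it is isotropic, so it is its own
annihilator. Poisson summation on $\K_{S'}$ gives the identity with both
sums restricted to this group and both products restricted to
$S'\setminus S$. Now let $S'$ increase and apply dominated convergence.
\end{proof}

\subsection{The completed series}

Let $\bs=(s_1,s_2,w)$. For $v\notin S$ put $x_j=p^{-s_j}$, $y=p^{-w}$,
$e_1=x_1+x_2$, $e_2=x_1x_2$, and
$$
R=(1-px_1^2y^2)(1-px_2^2y^2)(1-p^2e_2^2y^2).
$$
Define
$\Phi_v(\bs;d):=L_v(s_1,d)L_v(s_2,d)\,\cc_v(d)^{-w}F_v(\bs;d)$, where, with
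$\chi=\chi_d(v)$,
\begin{equation}\label{eq:F}
(1-y^2)R\,F_v=
\begin{cases}
(1+e_2y^2)(1+pe_2y^2)-\chi e_1y^2(1+pe_2),&\chi=\pm1,\\
1+pe_2y^2,&\chi=0.
\end{cases}
\end{equation}
This is the local factor of type $A_3$ of Chinta and Gunnells \cite{CG}.
After multiplication by $(1-x_1^2)(1-x_2^2)(1-y^2)R$, the three coordinates
of $\Phi_v$ are
\begin{equation}\label{eq:coords}
\begin{aligned}
a&=(1+e_2)(1+e_2y^2)(1+pe_2y^2)-e_1^2y^2(1+pe_2),\\
b&=e_1(1-y^2)(1-pe_2^2y^2),\\
c&=y(1+pe_2y^2)\bigl((1+e_2)^2-e_1^2\bigr).
\end{aligned}
\end{equation}
By \eqref{eq:H} we get $\sH_v\Phi_v(\bs;n)=L_v(w,n)\widetilde F_v(\bs;n)$.
Here, with $\chi=\chi_n(v)$, the product
$(1-x_1^2)(1-x_2^2)R\,\widetilde F_v$ equals
\begin{equation}\label{eq:Ftilde}
\begin{cases}
(1+e_2)(1+pe_2y^2)(1+\chi e_2y)-\chi e_1^2y(1+\chi pe_2y),&\chi=\pm1,\\
e_1(1-pe_2^2y^2),&\chi=0.
\end{cases}
\end{equation}

Consider the involutions
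\begin{gather*}
\gamma_1\bs=(1-s_1,\,s_2,\,w+s_1-\hf),\qquad
\gamma_2\bs=(s_1,\,1-s_2,\,w+s_2-\hf),\\
\gamma_3\bs=(s_1+w-\hf,\,s_2+w-\hf,\,1-w).
\end{gather*}
They generate the Weyl group of type $A_3$ with simple roots $s_1-\hf$,
$s_2-\hf$, $w-\hf$. By \eqref{eq:F}, $F_v$ is invariant under $\gamma_1$ and
$\gamma_2$. The map $\gamma_3$ exchanges $e_2$ with $pe_2y^2$ and fixes
$e_2y$ and $e_1^2y$, so \eqref{eq:Ftilde} gives
$\widetilde F_v(\gamma_3\bs;n)=\cc_v(n)^{1/2-w}\widetilde F_v(\bs;n)$. Hence
\begin{equation}\label{eq:localFE}
\Phi_v(\gamma_j\bs)=\sG_v(s_j)\Phi_v(\bs)\quad(j=1,2),\qquad
\Phi_v(\gamma_3\bs)=\sG^*_v(w)\Phi_v(\bs).
\end{equation}

The completed series is $Z(\bs;f):=\sum_{d\in\K}f(d)\Phi^S(\bs;d)$, where
$$
\Phi^S(\bs;d):=L^S(s_1,d)L^S(s_2,d)\,\cc^S(d)^{-w}\prod_{v\notin S}F_v(\bs;d).
$$
When $s_1=s_2=\hf$ we write $w$ in place of $\bs$. In that case
$F_v=1+O(p^{-2\Re w})$. So $\Phi^S(w;d)$ is holomorphic for $\Re w>\hf$, and
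\begin{equation}\label{eq:Phibound}
\Phi^S(w;d)\ll_\eta|L^S(\hf,d)|^2\,\cc(d)^{-\Re w}
\qquad(\hf+\eta\le\Re w\le3).
\end{equation}
By \eqref{eq:fourth}, the series $Z(w;f)$ converges absolutely for
$\Re w>1$.

The next result is known in other normalizations \cite{DGH,CG}. We give the
proof because we need its exact form for arbitrary $f$.

\begin{proposition}\label{prop:FE}
Put $\Xi(w)=\ell(w)^4\ell(1-w)^4$. Then $\Xi(w)Z(w;f)$ is entire and
polynomially bounded in vertical strips, and
\begin{equation}\label{eq:globalFE}
Z(w;f)=\Delta^{2-4w}\,Z\bigl(1-w;\,\sM_S(w)f\bigr).
\end{equation}
Moreover $\sM_v(w)\Phi_v(w)=\Phi_v(1-w)$ for $v\notin S$.
\end{proposition}

\begin{proof}
Let $\Pi(\bs)$ be the product of $\ell(\hf+\alpha(\bs))$ over the twelve
roots $\alpha$; it is invariant under the Weyl group. By the convexity
bound, $\Pi Z$ is holomorphic on the tube
$\Omega_1=\{\Re s_1,\Re s_2>\frac14,\ \Re w>3\}$. If all three real parts
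exceed $3$, Lemma~\ref{lem:poisson} gives
\begin{equation}\label{eq:nexp}
Z(\bs;f)=\sum_{n\in\K}\sH_Sf(n)\,L^S(w,n)\prod_{v\notin S}\widetilde F_v(\bs;n).
\end{equation}
This continues $\Pi Z$ to $\Omega_2=\{\Re s_1,\Re s_2>3,\ \Re w>\frac14\}$.
Apply \eqref{eq:FE} term by term, to the defining series for $j=1,2$ and to
\eqref{eq:nexp} for $j=3$. On the nonempty sets
$\Omega_1\cap\gamma_j\Omega_1$ and $\Omega_2\cap\gamma_3\Omega_2$,
respectively, we obtain
\begin{equation}\label{eq:simpleFE}
\begin{aligned}
Z(\bs;f)&=\Delta^{1/2-s_j}Z(\gamma_j\bs;\sG_S(s_j)f)\qquad(j=1,2),\\
Z(\bs;f)&=\Delta^{1/2-w}Z(\gamma_3\bs;\sG_S^*(w)f).
\end{aligned}
\end{equation}

Bochner's theorem \cite[Theorem~2.5.10]{Ho} says that a holomorphic function
on a connected tube extends to the convex hull. The extension omits every
value that the original omits, so it has the same supremum. Thus $\Pi Z$
extends to the convex hull $\Omega$ of $\Omega_1\cup\Omega_2$. On $\Omega$
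every positive root has real part greater than $-\frac14$.

For a reduced word $\gamma=\gamma_{j_1}\cdots\gamma_{j_k}$, define $Z$ on
$\gamma\Omega$ by applying \eqref{eq:simpleFE} for $j_1,\dots,j_k$ in turn.
The local operators are then evaluated at points $\hf+\beta(\bs)$ with
$\beta\circ\gamma$ a negative root. These points have real part less than
$\frac34$, so $\Pi Z$ is holomorphic on $\gamma\Omega$. The definition agrees
with the one for $\gamma_{j_1}\cdots\gamma_{j_{k-1}}$ on a nonempty open
set. Adjoin these tubes one at a time, in order of length, and take the
convex hull after each step. Two convex tubes have connected intersection,
so the extensions are consistent. The final tube is $\mathbb C^3$.

On the line $s_1=s_2=\hf$, the function $\Pi$ is a nonzero multiple of
$\Xi$. The maps $\gamma_3,\gamma_1,\gamma_2,\gamma_3$ send
$$
(\hf,\hf,w)\mapsto(w,w,1-w)\mapsto(1-w,w,\hf)\mapsto(1-w,1-w,w)
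\mapsto(\hf,\hf,1-w).
$$
Hence \eqref{eq:simpleFE} gives \eqref{eq:globalFE}, and \eqref{eq:localFE}
gives the local identity.

Finally, a bound $\exp(O(1+|\bs|^2))$ over compact sets of real parts holds
on $\Omega_1\cup\Omega_2$. It is preserved by \eqref{eq:simpleFE}. It is also
preserved by Bochner's theorem, as one sees on multiplying by a power of
$\exp(s_1^2+s_2^2+w^2)$. On vertical lines with $\Re w>1$ or $\Re w<0$ the
function $\Xi Z$ is polynomially bounded. The Phragm\'en--Lindel\"of
principle finishes the proof.
\end{proof}

\subsection{Decomposition of the moment series}\label{subsec:decomp}

Our object is the series
$$
Z^*(w;f):=\sum_{d\in\K}f(d)\,L^S(\hf,d)^2\,\cc^S(d)^{-w}\qquad(\Re w>1).
$$
From now on $\sigma=\Re w$, $x=p^{-1/2}$ and $y=p^{-w}$. The local factor of
$Z^*$ is
\begin{equation}\label{eq:phi}
\phi_v(w):=L_v(\hf,\cdot)^2\,\cc_v^{-w}
=\Bigl(\frac{1+x^2}{(1-x^2)^2},\ \frac{2x}{(1-x^2)^2},\ y\Bigr).
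\end{equation}
We rescale $\phi_v$ so that its first coordinate matches that of $\Phi_v$
exactly. By \eqref{eq:coords},
\begin{equation}\label{eq:sieve}
\mu_v(w)\phi_v(w)=\Phi_v(w)+\rho_v(w),\qquad\rho_v(w)=(0,\beta_v,\kappa_v),
\end{equation}
where
\begin{gather*}
\mu_v=\frac1{(1-y^2)^4}\Bigl((1+y^2)(1+x^2y^2)-\frac{8x^2y^2}{1+x^2}\Bigr),\\
\beta_v=\frac{4xy^2}{(1+x^2)(1-y^2)^4},\qquad
\kappa_v=\frac{x^2y^3}{(1-y^2)^4}\Bigl(1+y^2-\frac8{1+x^2}\Bigr).
\end{gather*}
For $\sigma\ge\frac13$ this gives
\begin{equation}\label{eq:sizes}
\beta_v\ll p^{-1/2-2\sigma},\qquad\kappa_v\ll p^{-1-3\sigma},\qquad
(1-y^2)^5\mu_v=1+O(p^{-4/3}).
\end{equation}

Call $S$ \emph{large} if, for all $v\notin S$, we have $|\mu_v(w)|\ge\hf$
when $\sigma\ge\frac13$ and $|F_v(z;\cdot)|\ge\hf$ when $\Re z\ge\hf$. This
holds once $S$ contains all places of norm below an absolute constant.
Until the proof of Theorem~\ref{thm:series} we assume that $S$ is large.
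Then
\begin{equation}\label{eq:mu}
\mu(w):=\prod_{v\notin S}\mu_v(w)=\zeta^S(2w)^5\mu_0(w),
\end{equation}
where $\mu_0$ and $1/\mu_0$ are holomorphic and bounded for
$\sigma>\frac13$. The pointwise reciprocal of $\Phi_v$ satisfies
\begin{equation}\label{eq:recip}
1/\Phi_v(z)=\bigl(1+O(p^{-1}),\ O(p^{-1/2}),\ O(p^{\Re z})\bigr)
\qquad(\Re z\ge\hf).
\end{equation}

Let $m$ run over square-free products of places outside $S$, with norm
$|m|$, and put $\rho_m=\bigotimes_{v\mid m}\rho_v$. Fix a smooth function $V$
supported in $[\hf,2]$ such that $\sum_HV(t/H)=1$ for $t\ge1$, where $H$
runs over $1,2,4,\dots$. Define the finite sum
$$
Z_H(w,z):=\sum_mV(|m|/H)\,Z\bigl(z;\,f\otimes\rho_m(w)\bigr).
$$
In the term indexed by $m$, the set $S$ is enlarged by the places dividing
$m$. Since $\rho_v(w)/\Phi_v(w)\ll p^{-1/2-2\sigma}$ for $\sigma>1$, we may
multiply \eqref{eq:sieve} over $v\notin S$ and expand. This gives
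\begin{equation}\label{eq:decomp}
\mu(w)Z^*(w;f)=\sum_HZ_H(w,w)\qquad(\sigma>1).
\end{equation}

\section{Dual contributions and proof of the main theorems}\label{sec:dual}

We show that $Z_H(w,w)$ equals a dual sum over $\cc(d)\le H$, up to an error
that is summable over $H$ when $\sigma>\frac13$. We then bound the nonpolar
part of the dual sum and identify its polar part. The theorems follow,
granted Proposition~\ref{prop:poles}, which is proved in
Section~\ref{sec:secondary}.

In this section $X\preccurlyeq Y$ means that
$X\ll_\e(HN)^\e(1+|w|+|z|)^{O(1)}Y$ for every $\e>0$, any absent variable
being omitted. We write $\cc(d)\sim N$ for $N/2<\cc(d)\le N$.

\subsection{A mean value estimate}

Let $r=(r_v)_{v\notin S}$ be a family of triples depending on $v$ only
through $p$. We say that $r$ has \emph{type} $\theta$ if
$$
r_v=\bigl(O(p^{-\theta-1/2}),\ O(p^{-\theta}),\ O(p^{-\theta+1/2})\bigr).
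$$
Put
$$
\Sigma_H(r;d):=\sum_mV(|m|/H)\prod_{v\mid m}r_v(d).
$$

\begin{lemma}\label{lem:mean}
If $r$ has type $\theta$, then, uniformly for bounded $\theta$,
$$
\sum_{\cc(d)\le N}|L^S(\hf,d)|^2\,|\Sigma_H(r;d)|
\ll(HN)^\e\,H^{1/2-\theta}N^{1/2}(N+H)^{1/2}.
$$
\end{lemma}

\begin{proof}
Write $r_v=(a_v,b_v,c_v)$, so that
$r_v(d)=a_v+b_v\chi_d(v)+(c_v-a_v)\mathbf 1_{\chi_d(v)=0}$, and factor
$m=m_1m_2m_3$ accordingly. Write $m_3\mid d$ if $d$ ramifies at every place
dividing $m_3$. Then
\begin{equation}\label{eq:split}
\Sigma_H(r;d)\ll H^\e\sum_{\substack{|m_1m_3|\le2H\\ m_3\mid d}}
|m_1|^{-\theta-1/2}|m_3|^{1/2-\theta}\,|Y_{m_1,m_3}(d)|,
\end{equation}
where, with $M=H/|m_1m_3|$,
$$
Y_{m_1,m_3}(d)=\sum_{(m_2,m_1m_3)=1}V(|m_2|/M)\prod_{v\mid m_2}b_v\chi_d(v).
$$

Let $K=\Q$. Represent $d$ by a square-free integer $\pm2^jm_3n$ with $n$ odd
and positive. Quadratic reciprocity and \eqref{eq:LS} give
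$$
\sum_{\substack{\cc(d)\le N\\ m_3\mid d}}|Y_{m_1,m_3}(d)|^2
\ll(HN)^\e\,\frac{N+H}{|m_3|}\,M^{1-2\theta}.
$$
By Cauchy's inequality, the sum in the lemma is therefore
$$
\ll(HN)^\e H^{1/2-\theta}(N+H)^{1/2}
\sum_{|m_1m_3|\le2H}\frac1{|m_1||m_3|^{1/2}}
\Biggl(\sum_{\substack{\cc(d)\le N\\ m_3\mid d}}|L^S(\hf,d)|^4\Biggr)^{1/2}.
$$
Cauchy's inequality in $m_3$, the divisor bound and \eqref{eq:fourth} show
that the sum over $m_1,m_3$ is $\ll(HN)^\e N^{1/2}$.

Let $K=\F_q(T)$. For a polar class we have $m_3=1$, and trivial estimation
gives $O(H^{1-\theta+\e})$, which is acceptable. Now let $d$ be nonpolar, and
put $\mathcal L=\log(2HN)$. Fix $0<\delta<\hf$. By \eqref{eq:Weil}, the
product
$$
\prod_{v\notin S,\ v\nmid m_1m_3}\bigl(1+b_vp^{\theta-s}\chi_d(v)\bigr),
$$
ordered by degree, is holomorphic for $\Re s>\hf$. Here we use that $b_v$
depends only on $\deg v$. On $\Re s=\hf+\delta$, the logarithm of its modulus
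is at most a constant times
$$
1+\sum_{k\ge1}q^{-k(1/2+\delta)}\min\bigl(q^k,q^{k/2}\mathcal L\bigr)
\ll_\delta\mathcal L^{1-2\delta}.
$$
Mellin inversion gives $Y_{m_1,m_3}(d)\ll(HN)^\e M^{1/2-\theta}$. Then
\eqref{eq:split} gives $\Sigma_H(r;d)\ll(HN)^\e H^{1/2-\theta}$. Sum over the
$O(N)$ classes, using \eqref{eq:theta} with $\vartheta=0$.
\end{proof}

\subsection{Passage to the dual sum}

Define families of triples, by pointwise division, as follows:
$$
r_v:=\frac{\rho_v(w)}{\Phi_v(z)}\quad(\Re z>\hf),\qquad
r_v':=\frac{\sM_v(z)\rho_v(w)}{\Phi_v(1-z)}\quad(\Re z<\hf).
$$
In the same two half-planes define the holomorphic functions
\begin{align*}
\cA_H(w,z;d)&:=f(d)\,\Phi^S(z;d)\,\Sigma_H(r;d),\\
\cB_H(w,z;d)&:=\Delta^{2-4z}\,(\sM_S(z)f)(d)\,\Phi^S(1-z;d)\,\Sigma_H(r';d).
\end{align*}
By definition, $Z_H(w,z)=\sum_d\cA_H(w,z;d)$ for $\Re z>1$. By
\eqref{eq:globalFE}, $Z_H(w,z)=\sum_d\cB_H(w,z;d)$ for $\Re z<0$.

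\begin{lemma}\label{lem:blocks}
Let $\frac13\le\sigma\le\frac9{20}$, fix $0<\eta<\frac1{20}$, and put
$\tau=\Re z$. For $\hf+\eta\le\tau\le1+\eta$ we have
\begin{equation}\label{eq:Ablock}
\sum_{\cc(d)\sim N}|\cA_H(w,z;d)|
\preccurlyeq N^{1/2-\tau}(N+H)^{1/2}H^{-2\sigma}.
\end{equation}
For $-\eta\le\tau\le\hf-\eta$ we have
\begin{equation}\label{eq:Bblock}
\sum_{\cc(d)\sim N}|\cB_H(w,z;d)|
\preccurlyeq N^{\tau-1/2}(N+H)^{1/2}H^{1-2\sigma-2\tau+2\eta}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:sizes} and \eqref{eq:recip}, the family $r$ has type
$\hf+2\sigma$. So \eqref{eq:Ablock} follows from \eqref{eq:Phibound} and
Lemma~\ref{lem:mean}.

For \eqref{eq:Bblock}, take $s=z$ in \eqref{eq:ABC}. Then
$$
A\ll1,\qquad |C|=p^{1/2-\tau}\ge1,\qquad B\ll p^{-1/2}|C|\le p^\eta.
$$
Put $\theta=2\sigma+2\tau-\hf-2\eta$, so that
$p^{-\theta}=p^{-1/2-2\sigma}|C|^2p^{2\eta}$. Now $\sM_v(z)\rho_v(w)$ is
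$\beta_v$ times the second column of \eqref{eq:matrix} plus $\kappa_v$ times
the third. The first of these two vectors is
$$
\bigl(O(p^{-\theta-1/2}),\ O(p^{-\theta}),\ O(p^{-\theta-1/2-\eta})\bigr).
$$
Every entry of the third column is $O(|C|^2p^{2\eta})$, so every entry of the
second vector is $O(p^{-\theta-5/6})$. Since $1-\tau\le1+\eta$,
\eqref{eq:recip} shows that $r'$ has type $\theta$. Apply
\eqref{eq:Phibound} and Lemma~\ref{lem:mean} again.
\end{proof}

\begin{proposition}\label{prop:dual}
For $\frac13\le\sigma\le\frac9{20}$,
$$
Z_H(w,w)-\sum_{\cc(d)\le H}\cB_H(w,w;d)\preccurlyeq H^{1-3\sigma}.
$$
\end{proposition}

\begin{proof}
Put
$$
k(z)=\frac{\Xi(z)}{\Xi(w)}\,\frac{H^{z-w}e^{(z-w)^2}}{z-w},
$$
and note that $|\Xi(w)|\gg1$ in the present strip. By
Proposition~\ref{prop:FE} and Cauchy's theorem,
$$
Z_H(w,w)=\frac1{2\pi i}\sum_d\Bigl(\int_{(1+\eta)}k(z)\cA_H(w,z;d)\,dz
-\int_{(-\eta)}k(z)\cB_H(w,z;d)\,dz\Bigr).
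$$
For $\cc(d)>H$ we leave the contours in place. By Lemma~\ref{lem:blocks}, a
dyadic block $\cc(d)\sim N$ contributes
$\preccurlyeq N^{-\eta}H^{1-3\sigma+3\eta}$, and this is summable over $N$.

For $\cc(d)\le H$ we move the first contour to $\Re z=\hf+\eta$ and the
second to $\Re z=\hf-\eta$. The first crosses no pole. The second crosses
$z=w$, which contributes $\cB_H(w,w;d)$. By Lemma~\ref{lem:blocks}, the new
integrals contribute in total
$$
\preccurlyeq H^{1/2+\eta-\sigma}H^{1/2-2\sigma}
+H^{1/2-\eta-\sigma}H^{1/2-2\sigma+4\eta}\ll H^{1-3\sigma+3\eta}.
$$
As $\eta$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\subsection{The nonpolar dual contribution}

Take $z=w$ and $\frac13\le\sigma\le\frac9{20}$. Then $A=1+O(p^{-1})$,
$B\ll p^{-\sigma}$, $C=p^{1/2-w}$ and
$\beta_v=4p^{-1/2-2w}(1+O(p^{-2\sigma}))$. By \eqref{eq:matrix},
$$
\sM_v(w)\rho_v(w)=\bigl(O(p^{-4\sigma}),\ 4p^{1/2-4w}+O(p^{1/2-6\sigma}),\
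O(p^{-5\sigma})\bigr).
$$
With \eqref{eq:recip} this gives
\begin{equation}\label{eq:rprime}
r'_v(d)=
\begin{cases}
4\chi_d(v)\,p^{1/2-4w}+O(p^{-4\sigma}),&\chi_d(v)\ne0,\\
O(p^{1-6\sigma}),&\chi_d(v)=0.
\end{cases}
\end{equation}
Consequently
\begin{equation}\label{eq:fourL}
\prod_{v\notin S}\bigl(1+r_v'(d)p^{-s}\bigr)=L^S(s+4w-\hf,d)^4\,I_d(s,w),
\end{equation}
where, for each $\delta>0$, the product $I_d$ converges absolutely and is
$O_\delta(\cc(d)^\e)$ for $\Re s\ge1-4\sigma+\delta$.

\begin{proposition}\label{prop:nonpolar}
For $\frac13\le\sigma\le\frac9{20}$,
$$
\sum_{1<\cc(d)\le H}|\cB_H(w,w;d)|\preccurlyeq H^{\lambda(\sigma)},\qquad
\lambda(\sigma):=\frac{1+6\vartheta-(3+16\vartheta)\sigma}{1+4\vartheta}.
$$
\end{proposition}

\begin{proof}
Consider a block of nonpolar classes with $\cc(d)\sim N\le H$. By
\eqref{eq:Bblock} with $z=w$ and $\eta$ small, it contributes
\begin{equation}\label{eq:first}
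\preccurlyeq N^{\sigma-1/2}H^{3/2-4\sigma}.
\end{equation}
For a second bound, write $\Sigma_H(r';d)$ as the Mellin integral of
\eqref{eq:fourL} against $\widehat V(s)H^s$, and move the contour to
$\Re s=1-4\sigma+\delta$ with $\delta$ small. No pole is crossed, because $d$
is nonpolar. Bound $L^S(\hf,d)^2$ by \eqref{eq:theta}, and bound the sum of
the fourth powers by \eqref{eq:fourth}. The block contributes
\begin{equation}\label{eq:second}
\preccurlyeq N^{\sigma+2\vartheta}H^{1-4\sigma}.
\end{equation}
The bound \eqref{eq:first} decreases with $N$, and \eqref{eq:second}
increases. Both equal $H^{\lambda(\sigma)}$ at $N=H^{1/(1+4\vartheta)}$.
\end{proof}

\subsection{The polar dual contribution}

For any $S$, large or not, and any polar class $d$, define
\begin{equation}\label{eq:T}
T_d(w):=\Delta^{2-4w}(\sM_S(w)f)(d)\,
\frac{L^S(\hf,d)^2\,L^S(4w-\hf,d)^4}{\zeta^S(2w)^5}\prod_{v\notin S}E_v(w;d),
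\end{equation}
where
$$
E_v(w;d):=\frac{(\sM_v(w)\phi_v(w))(d)}
{(1-p^{-2w})^5\,L_v(\hf,d)^2\,L_v(4w-\hf,d)^4}.
$$
Apply $\sM_v(w)$ to \eqref{eq:sieve} and use the local identity in
Proposition~\ref{prop:FE}. For $v$ outside a large set, and $z=w$, we get
\begin{equation}\label{eq:Mphi}
\mu_v(w)\,\sM_v(w)\phi_v(w)=\Phi_v(1-w)\,(1+r'_v).
\end{equation}
By \eqref{eq:sizes} and \eqref{eq:rprime}, it follows that
$E_v=1+O(p^{-11/10})$ for $\frac13\le\sigma\le\frac9{20}$. So the product in
\eqref{eq:T} converges absolutely and is bounded in that strip.

\begin{theorem}\label{thm:series}
Let $S$ and $f$ be arbitrary, and put
$$
\sigma_0:=\frac{1+6\vartheta}{3+16\vartheta}\in\Bigl[\frac13,\frac38\Bigr).
$$
The function $\ell(w)^4\,\ell(4w-\hf)^4\,\zeta^S(2w)^5Z^*(w;f)$ continues
holomorphically to $\sigma>\sigma_0$, and is polynomially bounded in closed
vertical strips there. Moreover
$$
\zeta^S(2w)^5\Bigl(Z^*(w;f)-\sum_{d\ \mathrm{polar}}T_d(w)\Bigr)
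$$
is holomorphic for $\sigma_0<\sigma<\frac9{20}$.
\end{theorem}

\begin{proof}
Adding a place $v$ to $S$ and replacing $f$ by $f\otimes\phi_v(w)$ changes
neither $Z^*$ nor $T_d$. Both are linear in $f$, and $\phi_v(w)$ is entire
and bounded in vertical strips. We may therefore assume that $S$ is large.

The function $\Xi(w)Z_H(w,w)$ is holomorphic for $\sigma>0$, and polynomially
bounded in closed vertical strips there. On $\sigma=2$ it is trivially
$\preccurlyeq H^{-3}$. On $\sigma=\frac25$ it is $\preccurlyeq H^{-1/10}$, by
Proposition~\ref{prop:dual} and \eqref{eq:Bblock}. By the
Phragm\'en--Lindel\"of principle the latter bound holds for
$\frac25\le\sigma\le2$. Hence \eqref{eq:decomp} continues
$\Xi(w)\mu(w)Z^*(w;f)$ holomorphically to $\sigma>\frac25$, with polynomial
growth.

By Propositions~\ref{prop:dual} and \ref{prop:nonpolar}, the series
$$
\mathcal R(w):=\sum_H\Bigl(Z_H(w,w)-\sum_{d\ \mathrm{polar}}\cB_H(w,w;d)\Bigr)
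$$
converges locally uniformly for $\sigma_0<\sigma\le\frac9{20}$, with
polynomial growth. For $\frac38<\sigma\le\frac9{20}$, \eqref{eq:rprime} gives
$\sum_H\Sigma_H(r';d)=\prod_v(1+r_v'(d))$, with absolute convergence. By
\eqref{eq:Mphi}, this means that $\sum_H\cB_H(w,w;d)=\mu(w)T_d(w)$ for polar
$d$. Therefore
$$
\mu(w)Z^*(w;f)=\mu(w)\sum_{d\ \mathrm{polar}}T_d(w)+\mathcal R(w)
\qquad\Bigl(\frac25<\sigma<\frac9{20}\Bigr).
$$
The right side is meromorphic for $\sigma_0<\sigma<\frac9{20}$, and its only
poles come from $L^S(4w-\hf,d)^4$. The theorem now follows from
\eqref{eq:mu}.
\end{proof}

We apply this to two series. For $K=\F_q(T)$, take $S=\{\infty\}$ and
$f=(0,0,1)$. The classes ramified at $\infty$ are those of $D$ and $uD$,
where $D$ is monic and square-free of odd degree and $u$ is a fixed
nonsquare constant. The substitution $T\mapsto uT$ exchanges the two kinds
and preserves $L$-functions. Hence
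\begin{equation}\label{eq:ZU}
\mathcal Z(U):=\sum_{g\ge0}M_2(g)U^{g+1}=\hf q^{-w}Z^*(w;f),
\qquad U=q^{-2w}.
\end{equation}

For $K=\Q$, take $S=\{2,\infty\}$ and $f=f_2\otimes f_\infty$. Here $f_2$ is
the indicator of odd valuation and $f_\infty$ is the indicator of the
positive class. Then
\begin{equation}\label{eq:ZQ}
Z_\Q(w):=\sum_{\substack{d\ge1\\ d\text{ odd, square-free}}}
L(\hf,\chi_{8d})^2\,d^{-w}=Z^*(w;f).
\end{equation}

\begin{proposition}\label{prop:poles}
\begin{enumerate}
\item If $\xi^4=q^{-1}$, then
$\mathcal Z(U)\sim6\xi^3\nu(\xi)(1-U/\xi^3)^{-4}$ as $U\to\xi^3$, where
$\nu(\xi)$ is the nonzero number \eqref{eq:nu}.
\item As $w\to\frac38$ we have $Z_\Q(w)\sim6\nu_\Q(w-\frac38)^{-4}$, where
$\nu_\Q$ is the nonzero number \eqref{eq:nuQ}.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
Here $\vartheta=0$, $\sigma_0=\frac13$ and $1/\zeta^S(2w)=1-qU$. By
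Theorem~\ref{thm:series}, $\mathcal Z(U)$ is meromorphic in $|U|<q^{-2/3}$.
Its poles have order at most four, and they lie among $U=q^{-2}$ and the four
roots of $U^4=q^{-3}$. These roots are the points $\xi^3$ with
$\xi=i^kq^{-1/4}$.

Apply Cauchy's formula on $|U|=q^{-2/3-\e}$, with $\e$ small. The circle
contributes the error in \eqref{eq:ff}, and the pole at $q^{-2}$ contributes
$q^{2g+1}P(g)$. The pole at $\xi^3$ contributes $\xi^{-3g}=i^{kg}q^{3g/4}$
times a cubic polynomial in $g$. By Proposition~\ref{prop:poles}, its leading
coefficient is $\nu(\xi)$. This proves \eqref{eq:ff} and \eqref{eq:alpha}.

Since $\mathcal Z$ has real coefficients, conjugate poles give conjugate
contributions, so $P$ and the $Q_m$ are real. Finally,
$$
\sum_{m=0}^3i^{-m}\alpha_m=4\nu(iq^{-1/4})\ne0 .
$$
The left side would vanish if $m\mapsto\alpha_m$ had period $1$ or $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
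We have $\sigma_0=6/17$ for $\vartheta=1/6$, and $\sigma_0=1/3$ for
$\vartheta=0$. By Mellin inversion,
$$
M_2(X;W)=\frac1{2\pi i}\int_{(2)}Z_\Q(w)\widehat W(w)X^w\,dw .
$$
The function $1/\zeta(2w)$ is holomorphic and polynomially bounded for
$\sigma\ge\Theta/2+\e$. By Theorem~\ref{thm:series} we may move the contour
to $\sigma=\max(\Theta/2,\sigma_0)+\e$, choosing $\e$ small and such that
this line avoids $\frac38$. The residues at $w=1$ and $w=\frac38$ are the two
main terms in \eqref{eq:Q}. If the second pole is not crossed, its residue is
smaller than the error term. Proposition~\ref{prop:poles} gives the cubic
coefficient of $Q_W$.

For \eqref{eq:omega}, note that when $\sigma>1$ the integral
$$
\int_1^\infty\bigl(M_2(X;W)-XP_W(\log X)\bigr)X^{-w-1}\,dX
$$
differs from $\widehat W(w)Z_\Q(w)$ by a function holomorphic away from
$w=1$. If \eqref{eq:omega} failed, the integral would be holomorphic for
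$\sigma>\frac38$, and it would be $o((w-\frac38)^{-4})$ as $w$ decreases to
$\frac38$. This contradicts Proposition~\ref{prop:poles}.
\end{proof}

\section{The periodic secondary term and its rational analogue}
\label{sec:secondary}

It remains to prove Proposition~\ref{prop:poles}. In both cases
$\zeta^S(2w)$ is finite and nonzero at the points in question. By
Theorem~\ref{thm:series}, it therefore suffices to find the leading Laurent
coefficients of the functions \eqref{eq:T}.

\subsection{The local factors at the secondary points}

Define polynomials in $\xi$ by
$$
\sa=1+\xi+\xi^2+\xi^3,\qquad\sbb=\sa+\xi^4,\qquad\sn=\sa^2+\xi^3,\qquad
J=\sbb^2-2\xi^2\sbb+\xi\sn,
$$
$$
\mathcal N=(1+\xi^4)\bigl(\sa^2\sn+\xi^2\sbb^2-2\xi\sa^2\sbb\bigr)
+2\xi\sbb\bigl(\sn\sbb-2\xi^2\sa^2\bigr)-\xi^2(1-\xi^4)^2\sa J,
$$
and put
$$
E(\xi):=\frac{(1-\xi^2)^2(1-\xi^4)^2\,\mathcal N(\xi)}
{(1-\xi^3)^5\,\sbb(\xi)^4}.
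$$

\begin{lemma}\label{lem:local}
Let $p=|v|$ be odd, and let $\chi=\chi_d(v)=\pm1$. Suppose that
$\xi^2=\chi p^{-1/2}$ and $\xi^3=p^{-2w}$. Then
$$
E_v(w;d)=E(\xi),\qquad
p^{-w}\bigl(\sM_v(w)(0,0,1)\bigr)(d)=-\frac{\xi^2\sa J}{\sbb^4},
$$
and both numbers are nonzero.
\end{lemma}

\begin{proof}
We have $\chi x=\xi^2$, $y^2=\xi^3$ and $p^{2w-2}=\xi^5$. Taking $s=w$ in
\eqref{eq:ABC} gives
$$
A=\frac{\sa}{\sbb},\qquad By=-\frac{\xi^3}{\sbb},\qquad
\chi BC=-\frac{\xi}{\sbb},\qquad C^2=\frac1\xi,\qquad
A_2=\frac{\sn}{\sbb^2}.
$$
Let $t_1,t_2,t_3$ be the values at $d$ of the three columns of
\eqref{eq:matrix}. Each is the first entry plus $\chi$ times the second.
Substitution gives
\begin{align*}
\sbb^4t_1&=\sa^2\sn+\xi^2\sbb^2-2\xi\sa^2\sbb,\\
\sbb^4x\,t_2&=\xi\sbb(\sn\sbb-2\xi^2\sa^2),\\
\sbb^4y\,t_3&=-\xi^2\sa J .
\end{align*}
The last line is the second formula of the lemma. By \eqref{eq:phi}, the
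three lines together give
$(\sM_v\phi_v)(d)=\mathcal N\,\sbb^{-4}(1-\xi^4)^{-2}$. Since
$L_v(\hf,d)^{-1}=1-\xi^2$ and $L_v(4w-\hf,d)^{-1}=1-\xi^4$, the first formula
follows.

The polynomials $\sa$, $\sbb$ and $J$ are monic with integer coefficients, of
degrees $3$, $4$ and $8$. The three summands of $\mathcal N$ have degrees
$16$, $15$ and $21$, so $-\mathcal N$ is also monic. All roots of these
polynomials are thus algebraic integers. The number $\xi$ is not one, because
$\xi^4=1/p$. As $0<|\xi|<1$, the remaining factors do not vanish either.
\end{proof}

\subsection{Evaluation of the four secondary poles}

\begin{proof}[Proof of Proposition~\ref{prop:poles}(1)]
Let $\xi^4=q^{-1}$. Exactly one polar class $d$ satisfies
$\chi_d(v)|v|^{-1/2}=\xi^{2\deg v}$ for all $v$. It is the trivial class if
$\xi$ is real, and the nonsquare constant class otherwise. For this class,
$$
L^S(4w-\hf,d)=(1-U^2/\xi^6)^{-1}\sim\hf(1-U/\xi^3)^{-1}\qquad(U\to\xi^3).
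$$
For the other polar class the corresponding function is regular at
$U=\xi^3$. At that point we also have
$$
\Delta^{2-4w}=\xi^4,\qquad L^S(\hf,d)^2=\frac{\xi^4}{(1-\xi^2)^2},\qquad
\frac1{\zeta^S(2w)^5}=-\frac{(1-\xi)^5}{\xi^5}.
$$
Lemma~\ref{lem:local} applies at every place $v$, including $\infty$, with
$\xi^{\deg v}$ in place of $\xi$. Inserting these values in \eqref{eq:T} and
\eqref{eq:ZU} gives the stated asymptotic, with
\begin{equation}\label{eq:nu}
\nu(\xi):=\frac{\xi^2(1-\xi)^3\,\sa(\xi)J(\xi)}{192\,(1+\xi)^2\,\sbb(\xi)^4}
\prod_{v\ne\infty}E\bigl(\xi^{\deg v}\bigr).
\end{equation}
The product converges absolutely, as noted after \eqref{eq:Mphi}. No factor
vanishes, by Lemma~\ref{lem:local}. Hence $\nu(\xi)\ne0$.
\end{proof}

\subsection{The secondary pole over $\Q$}

\begin{proof}[Proof of Proposition~\ref{prop:poles}(2)]
The only polar class is $d=1$, and
$\zeta^S(4w-\hf)\sim\frac18(w-\frac38)^{-1}$. For $v\in\{2,\infty\}$ put
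$\omega_v=(\sM_v(\frac38)f_v)(1)$. By \eqref{eq:T} and
Lemma~\ref{lem:local}, the stated asymptotic holds with
\begin{equation}\label{eq:nuQ}
\nu_\Q:=\frac{\omega_2\,\omega_\infty}{6\cdot8^4}\,
\frac{\zeta^S(\hf)^2}{\zeta^S(\frac34)^5}\prod_{p>2}E(p^{-1/4}),
\end{equation}
provided that this number is nonzero. The product over $p$ is nonzero by
Lemma~\ref{lem:local}, and $\zeta$ has no zero in $(0,1)$. So only $\omega_2$
and $\omega_\infty$ need to be examined.

Let $\delta_1$ be the indicator of the trivial class. The matrix of
$\sG_v^*$ is symmetric, so
\begin{equation}\label{eq:omegav}
\omega_v=\sum_{d\in\K_v}(\sG_v^*\delta_1)(d)\;G_v(\tfrac38,d)^2\;
(\sG_v^*f_v)(d).
\end{equation}
At the real place $f_\infty=\delta_1$, and $G_\infty(\frac38,\cdot)$ is
positive. Thus \eqref{eq:omegav} is the squared length of a nonzero real
vector, and $\omega_\infty>0$.

Now let $v=2$, and define $A,B,C$ by \eqref{eq:ABC} with $p=2$ and
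$s=\frac38$. We have
$$
(\sG_2^*\delta_1)(d)=\frac18\sum_{n\in\K_2}G_2(\tfrac38,n)(d,n)_2,\qquad
f_2(d)=\frac{1-(d,5)_2}2 .
$$
The operator $\sG_2^*$ multiplies the character $(\cdot,n)_2$ by
$G_2(\frac38,n)$. The usual formulas for the dyadic Hilbert symbol give the
following table.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc}
d&G_2&4\,\sG_2^*\delta_1&\sG_2^*f_2\\\hline
1&A+B&A+C^2+2C^3&B\\
5&A-B&A+C^2-2C^3&B\\
-1,\,-5&C^2&A-C^2&B\\
\pm2,\,\pm10&C^3&B&A
\end{array}
$$
Hence \eqref{eq:omegav} becomes
$$
\omega_2=\frac B2\Bigl((A+C^2)(A^2+B^2)+AC^3(C+4B)+(2A-1)C^6\Bigr).
$$
Here $A=0.86\ldots$, $B=-0.21\ldots$ and $C=1.09\ldots$. The three terms in
the bracket are therefore positive, and $\omega_2<0$.
\end{proof}

\subsection{Comparison with earlier work}

Several ingredients above are borrowed. The continuation of the completed
series by Bochner's theorem follows Diaconu, Goldfeld and Hoffstein
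\cite{DGH}. Sieving such a series down to square-free discriminants is the
method of \cite{DGH} and \cite{DW}. Diaconu and Twiss \cite{DT} express
secondary residues as Euler products built from $3\times3$ local matrices,
as we do in \eqref{eq:T}. The large sieve is applied to twisted double
Dirichlet series in \cite{BGL}. The idea that an exact treatment of the sieve
can uncover a new pole is Florea's \cite{Fl1}, and the need to keep every
pole on the secondary circle was pointed out by Jung \cite{Jung}.

What is new is the decomposition \eqref{eq:sieve}, the dual formula of
Proposition~\ref{prop:dual}, and the factorization \eqref{eq:fourL}, which
together locate the pole and reach past it. This pole is of a different kind
from the one at $w=\frac34$ in the third moment \cite{DGH,DW}, and from those
predicted in \cite{DT}. Those are poles of the completed series. By
Proposition~\ref{prop:FE}, our completed series has no pole in $0<\Re w<1$.

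Two questions remain open. First, we do not prove that the error term in
\eqref{eq:ff} is sharp. The exponent $\frac13$ comes from the range
$\cc(d)\asymp H$, and lowering it by this method would require cancellation
in the sum over $d$ beyond Lemma~\ref{lem:mean}. Second, over $\Q$ we cannot
make the secondary term dominate the error in \eqref{eq:Q} unconditionally,
because $Z_\Q(w)$ may have poles at the zeros of $\zeta(2w)$.

\end{document}
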